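\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Mom}{\mathsf{P}}
\newcommand{\remark}{\medskip\noindent{\bf Remark} }
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\noindent{\LARGE\bf Heat transport and strictly positive entropy production in the $P(\phi)_2$ quantum field theory\par}

\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract}.
Two half-lines of the $P(\phi)_2$ field are prepared at temperatures $T_L>T_R$ and evolved with the interacting dynamics, without cutoffs and without perturbation theory. For every coupling and every pair of temperatures we prove that the time-averaged heat current stays bounded away from zero. The asymptotic entropy production is at least $(p_L-p_R)^2/(2T_L^2s_L+2T_R^2s_R)>0$, where $p$ and $s$ are the equilibrium pressure and entropy density. At high temperature, with the long-time limit taken first, the current has the universal value $\frac{\pi}{12}(T_L^2-T_R^2)$ up to $o(T_L^2)$. Spacetime averages of the evolved state accumulate at locally normal steady states with strictly positive current. No ergodicity or local equilibrium is assumed. The main tool is a local canonical transformation which cuts an interval out of the field and closes it into a circle at bounded cost in interacting energy. It assigns a von Neumann entropy to intervals, for which we prove a second law.\par}

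\section{Introduction}

When two infinite reservoirs at temperatures $T_L>T_R$ are brought into contact, a mean heat current $J$ flows between them and entropy is produced at the rate $(T_R^{-1}-T_L^{-1})J$. Ruelle \cite{Ruelle} and Jak\v{s}i\'c and Pillet \cite{JP01} showed that for $C^*$-dynamical systems this rate is never negative. It is much harder to show that it does not vanish. The standard examples are quasi-free systems \cite{AP} and free reservoirs joined by a weak localized interaction \cite{JP02,FMU}. If the reservoirs themselves interact, the heat might spread diffusively, and the current would then die out.

For interacting quantum fields the subject was taken up by Drago, Faldino and Pinamonti \cite{DFP}. They defined relative entropy and entropy production, as formal power series, for the KMS states of Fredenhagen and Lindner \cite{FL}, and they found zero entropy production per unit volume in the steady states they considered. Their paper ends by asking for a computation of energy fluxes, for a second law, and for an entropy defined on a wider class of states. Hack and Verch \cite{HV} studied the two-temperature problem in the same framework and concluded that perturbation theory seems insufficient to describe thermalization.

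Outside perturbation theory the two-temperature problem is solved for free fields \cite{DLSB} and for two-dimensional conformal theories. In the latter $J=\frac{\pi c}{12}(T_L^2-T_R^2)$, where $c$ is the central charge, by the work of Bernard and Doyon \cite{BD} and of Hollands and Longo \cite{HL}. Both solutions use the explicit form of the time evolution. For other theories there are predictions based on a hydrodynamic ansatz \cite{CKY,BD16,CDY}. The closest earlier result is due to Doyon \cite{Doyon}. He used the fact that the relativistic energy current is itself a conserved density to derive $J\ge\frac12(p_L-p_R)$, with $p_L,p_R$ the pressures of the reservoirs. His derivation assumes that a steady state is reached and that the pressure profile satisfies a weak form of monotonicity. To our knowledge neither assumption has been verified, and no nonzero current has been established non-perturbatively, in any $P(\phi)_2$ model with a genuine interaction.

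\bigskip

Here we treat the $P(\phi)_2$ models at arbitrary coupling, with the interaction present on the whole line. Let $J(t)$ be the energy current at the junction averaged over the time interval $[0,t]$, and let $s_L,s_R$ be the entropy densities of the reservoirs. Theorem \ref{th:main} shows that for all $T_L>T_R>0$
\begin{equation}\label{eq:intro1}
\liminf_{t\to\infty}\Big(\frac1{T_R}-\frac1{T_L}\Big)J(t)\ \ge\ \frac{(p_L-p_R)^2}{2\,(T_L^2s_L+T_R^2s_R)}\ >\ 0\,.
\end{equation}
Thus heat transport is ballistic and Fourier's law fails. The theorem also gives an upper bound, and it shows that every limit point $J$ of $J(t)$ satisfies
\begin{equation}\label{eq:intro2}
J=\frac{\pi}{12}(T_L^2-T_R^2)+o(T_L^2)\qquad\text{as }T_L\to\infty\,.
\end{equation}
In \eqref{eq:intro2} time goes to infinity first, so the formula holds after arbitrarily many collisions. Theorem \ref{th:ness} provides steady states with nonzero current.

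The mechanism is the following. By causality, only the interval $[-t,t]$ is disturbed at time $t$. The pressure difference has pushed the momentum $(p_L-p_R)t$ into it, while its energy is unchanged and its entropy has not decreased. At fixed energy, a moving medium has less entropy than a medium at rest. The deficit must be made up by heat passing from the hot half to the cold half, and this gives \eqref{eq:intro1}. The argument can be seen as a nonlinear version of Mazur's bound \cite{Mazur}. The comparison with local Gibbs states is familiar from the entropy method for the Euler equations \cite{NY}, where it is combined with an ergodic hypothesis; see also \cite{DFH} for a formal discussion in field theory.

Most of the work goes into giving a meaning to the entropy of an interval, since local algebras are of type III and a lattice regularization destroys momentum conservation. It is known that entropies can be attached to intermediate type I factors \cite{DL,Narnhofer,LX}. We construct an explicit factor of this kind, naturally identified with the algebra of the field on a circle, and we control the interacting energy under the identification. The construction is a symplectic variant of the smooth periodization used in wavelet theory \cite{Wickerhauser}.

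We do not prove that $J(t)$ converges: the results hold for all its limit points. We also do not recover Doyon's constant in general. For small $T_L-T_R$, the bound \eqref{eq:intro1} is half of his conditional one.

\bigskip

The rest of this introduction fixes the model and lists the known facts we use. Section 2 constructs the local entropy. Section 3 deals with the thermodynamic limit, and Section 4 with the two-temperature problem. Open questions are mentioned in Section 5. Two appendices contain the computations with the stress-energy tensor and a Gaussian estimate.

\subsection{Brief introduction to the $P(\phi)_2$ model}

Fix $m>0$ and a real polynomial $P$ of degree $2n\ge2$ with positive leading coefficient. Put $U(z)=\frac12m^2z^2+P(z)$ and $\epsilon=(m^2-\partial_x^2)^{1/2}$.

Let $X$ be a finite disjoint union of lines and circles. A {\bf state on $X$} is a regular state of the Weyl algebra generated by the $e^{i\phi(f)+i\pi(g)}$, where $f,g\in C_c^\infty(X;\R)$ and $[\phi(f),\pi(g)]=i\int fg$. Two states {\bf agree on} an open set if they coincide on the Weyl operators supported there.

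For compact $X$ we use the Fock representation on $L^2(\mu_X)$, where $\mu_X$ is the Gaussian measure with covariance $(2\epsilon)^{-1}$. We identify normal states with density matrices. The vacuum is $\Omega$, the free Hamiltonian is $H_0=d\Gamma(\epsilon)$ and the momentum is $\Mom$. We write $\D$ for the polynomials in finitely many Fourier modes of $\phi$.

Choose an even function $0\le\zeta\in C_c^\infty(-1,1)$ with $\int\zeta=1$ and put $\zeta_y=\zeta(\cdot-y)$. A subscript $\delta$ on a field denotes convolution with $\delta^{-1}\zeta(\cdot/\delta)$. Let $j_\pm=\pi\mp\partial_x\phi$, and let $c_\delta$ and $d_\delta$ be the variances of $\phi_\delta(x)$ and $j_{\pm,\delta}(x)$ in the free vacuum \emph{on the line}. For a polynomial $Q$ we set, on every $X$,
\begin{equation}\label{eq:wick}
\wick{Q}(f)=\lim_{\delta\to0}\int f\,\big(e^{-c_\delta\partial^2/2}Q\big)(\phi_\delta)\,dx\,,\qquad
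\wick{j_\pm^2}(f)=\lim_{\delta\to0}\int f\,(j_{\pm,\delta}^2-d_\delta)\,dx\,.
\end{equation}
On a circle the first limit exists in $L^q(\mu_X)$ for all $q<\infty$, hence in probability in every normal state. The second exists as a form on $D(H_0^{1/2})$, see Appendix \ref{ap:quadratic}. With this convention the law of $\wick Q(f)$ and the expectation of $\wick{j_\pm^2}(f)$ depend only on the state near the support of $f$. The {\bf stress-energy tensor} is
\begin{equation}\label{eq:T}
\begin{gathered}
T^{00}=\tfrac14\wick{j_+^2+j_-^2}+\wick U\,,\qquad T^{01}=T^{10}=\tfrac14\wick{j_+^2-j_-^2}\,,\\
T^{11}=\tfrac14\wick{j_+^2+j_-^2}-\wick U-\tfrac1{4\pi}\wick{P''}\,.
\end{gathered}
\end{equation}
On the circle of length $L$ we have $T^{01}(1)=\Mom$. The Hamiltonian is $H=T^{00}(1)=H_0+\wick P(1)+\kappa_L$, where the Casimir constant $\kappa_L$ tends to zero as $L\to\infty$.

We use four classical results. For (F1) and (F2) see \cite{SHK,Simon}.
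\begin{itemize}
\item[(F1)] (Nelson's bound) Let $X$ be compact. Call a real random variable $F$ {\bf stable} if there are $F_\delta$, $0<\delta<\frac12$, such that $F$ and $F_\delta$ lie in the sum of the Wiener chaoses of order at most $2n$ and, for some $C,\alpha>0$,
\[
\|F-F_\delta\|_{L^2(\mu_X)}\le C\delta^\alpha,\qquad F_\delta\ge-C|\log\delta|^n .
\]
Then $e^{-F}\in L^q$ for all $q<\infty$, and the negative part of $F$ satisfies $F_-\le\eta H_0+C_\eta$ for every $\eta>0$. Here $C_\eta$ depends on $F$ only through $C$ and $\alpha$. If $Q$ is bounded below, $\deg Q\le2n$, and $f\ge0$ is bounded, then $\wick Q(f)$ is stable.
\item[(F2)] On a circle, $H$ is self-adjoint as a form sum on $D(H_0^{1/2})\cap D(|\wick P(1)|^{1/2})$ and commutes with $\Mom$. It has compact resolvent, its lowest eigenvalue $E_L$ is simple, and its eigenvectors lie in $L^4(\mu_X)$.
\item[(F3)] (Spectrum condition \cite{HO}, see also \cite{JR}) On every circle $|\Mom|\le H-E_L$.
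\item[(F4)] (Finite propagation speed \cite{GJ,GeJ}) The von Neumann algebra $\mathcal A(a,b)$ generated by the Weyl operators in $(a,b)$ is canonically the same for all circles containing $[a,b]$. Conjugation by $e^{itH}$ maps $\mathcal A(a,b)$ into $\mathcal A(a-|t|,b+|t|)$, and this map does not depend on the circle, provided that it contains $[a-|t|,b+|t|]$.
\end{itemize}
The first assertion in (F4) is the local quasi-equivalence of the free vacua \cite{Verch}. The second follows, on circles as on the line, from the Trotter formula: the free evolution has these properties, and by \eqref{eq:wick} the interaction density is the same local operator on all circles.

By (F1), the operators $H_0$ and $|\wick Q(1)|$ with $\deg Q\le2n$ are form bounded by $H$. In particular $e^{-\beta H}$ has finite trace for all $\beta>0$.

\subsection{Entropy of density matrices}

The von Neumann entropy $S(\rho)=-\Tr\rho\log\rho$ is concave and satisfies $|S(\rho_{12})-S(\rho_1)|\le S(\rho_2)$ on a tensor product. Each set $\{\rho:\rho(H_0)\le E\}$ is compact in trace norm, and $S$ is continuous on it. We refer to \cite{Wehrl} for these facts. Positivity of the relative entropy is the Gibbs inequality
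\begin{equation}\label{eq:gibbs}
S(\rho)\le\rho(A)+\log\Tr e^{-A}\,.
\end{equation}
On a circle of length $L\ge1$, with periodic or antiperiodic fields, $\log\Tr e^{-\gamma H_0}\le CL/\gamma$ for all $\gamma>0$. Optimizing \eqref{eq:gibbs} over $A=\gamma H_0$ gives
\begin{equation}\label{eq:free-entropy}
S(\rho)\le C\sqrt{L\,\rho(H_0)}\,.
\end{equation}

\section{Local entropy in $P(\phi)_2$}

In this section all circles have length at least $20$. Constants do not depend on the state, on the space $X$ or on the points under consideration.

\subsection{Local kinetic energy}

Multiply the convolution kernel of $\epsilon$ on $\R$ by an even smooth function supported in $(-1,1)$ and equal to $1$ near $0$. The resulting operator $\epsilon_0$ acts on every $X$, and $\epsilon-\epsilon_0$ is a Fourier multiplier with rapidly decreasing symbol.

\begin{definition}
Let $\omega$ be a state on $X$ with GNS vector $\Psi$. We say that $\omega$ has {\bf locally finite kinetic energy} if $\Phi=\phi(\cdot)\Psi$ and $\Pi=\pi(\cdot)\Psi$ are well-defined distributions with values in the GNS space and
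\[
k_\omega(y):=1+\|\zeta_y(\epsilon_0\Phi+i\Pi)\|_{L^2}^2+\|\zeta_y\Phi\|_{H^{-1}}^2
\]
is a locally integrable function of $y$.
\end{definition}

The number $k_\omega(y)$ depends only on the state on $(y-2,y+2)$.

\begin{proposition}\label{pr:normal}
Let $X$ be compact, of total length $L$, with periodic or antiperiodic fields on each component. A state $\omega$ has locally finite kinetic energy if and only if it is normal and $\omega(H_0)<\infty$. In that case
\[
C^{-1}\int_Xk_\omega\ \le\ \omega(H_0)+L\ \le\ C\int_Xk_\omega\,.
\]
\end{proposition}

\begin{proof}
In Fourier space one sees that $\int\|\zeta_yF\|_{H^l}^2\,dy$ is comparable to $\|F\|_{H^l}^2$ for $l=0,-1$, uniformly in $L$. Since $\epsilon-\epsilon_0$ is bounded from $H^{-1}$ to $L^2$, the integral $\int k_\omega$ is comparable to $L+\|\epsilon\Phi+i\Pi\|_{L^2}^2+\|\Phi\|_{H^{-1}}^2$. In terms of the annihilation operators $a_k$ of the Fourier modes,
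\[
\tfrac12\|\epsilon\Phi+i\Pi\|_{L^2}^2=\sum_k\epsilon_k\|a_k\Psi\|^2=:E\,,\qquad
\|\Phi\|_{H^{-1}}^2\le C\sum_k\epsilon_k^{-3}\big(1+\|a_k\Psi\|^2\big)\le C(L+E)\,.
\]
It remains to show that $E<\infty$ implies normality. The restriction of $\omega$ to finitely many modes is a density matrix, by the Stone--von Neumann theorem. Its tensor product with the vacuum of the other modes lies in the compact set $\{\rho(H_0)\le E\}$. A limit point of these states coincides with $\omega$ on Weyl operators of trigonometric polynomials. By continuity of $\Phi$ and $\Pi$ it equals $\omega$.
\end{proof}

\subsection{Welding}

We want to cut $X$ at two points and reconnect the four ends crosswise. The obvious way is to rotate the two fields into each other by a position-dependent angle. This has a logarithmically divergent energy cost, which we remove by a correction of lower order.

Let $\theta$ be smooth, with $\theta(x)=0$ for $x\le-\frac12$ and $\theta(x)+\theta(-x)=\frac\pi2$. Let $G$ be convolution with $\frac12\sgn(x)\chi(x)$, where $\chi\in C_c^\infty(-\frac14,\frac14)$ is even, equals $1$ near $0$ and satisfies $\|\theta'\|_\infty\|\chi\|_1<1$. On $\R^2$-valued functions define
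\begin{equation}\label{eq:M}
M=R\,\big(1-\tfrac12\theta'\mathsf AG\big)\,,\qquad R=e^{\theta\mathsf A}\,,\qquad
\mathsf A=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.
\end{equation}

\begin{proposition}\label{pr:M}
The operators $M$ and $M^*$ are invertible on every $L^q$ and on $C_c^\infty$. The kernels of $M-R$ and $M^{-1}-R^{-1}$ are supported in $(-1,1)^2$. The operator
\[
D:=M^*\epsilon_0M-\epsilon_0
\]
has kernel supported in $(-2,2)^2$ and is bounded from $H^{-1}$ to $L^2$.
\end{proposition}

\begin{proof}
The Neumann series gives invertibility on $L^q$ and the support of the kernels. The inverses preserve smoothness because $G$ gains one derivative. The support of $D$ follows because $\epsilon_0$ has range less than $1$ and commutes with constant rotations.

The symbol of $G$ is $1/(ik)$ up to a rapidly decreasing term. Hence $1-\frac12\theta'\mathsf AG$ and its adjoint both have symbol $1+i\theta'\mathsf A/(2k)+O(k^{-2})$. The symbol of $R^*\epsilon_0R$ is $|k|-i\sgn(k)\theta'\mathsf A+O(|k|^{-1})$. In the product of the three operators the terms of order zero cancel. So $D$ is a pseudodifferential operator of order $-1$.
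\end{proof}

Let $y_1,y_2\in X$ be at distance at least $20$. Near these points write $\phi=(\phi_1,\phi_2)$ with $\phi_i(x)=\phi(y_i+x)$, and similarly for $\pi$. Put
\[
\tilde\phi=M\phi\,,\qquad\tilde\pi=(M^*)^{-1}\pi\,,
\]
and leave the fields unchanged elsewhere. The new fields satisfy the canonical commutation relations. We have $\tilde\phi=(\phi_1,\phi_2)$ for $x<-1$ and $\tilde\phi=(\phi_2,-\phi_1)$ for $x>1$. They therefore live on a new space $\tilde X$, in which a \emph{first strand} joins the left side of $y_1$ to the right side of $y_2$, and a \emph{second strand} joins the other two ends.

This isomorphism of Weyl algebras is the {\bf weld} at $(y_1,y_2)$. It maps a state $\omega$ on $X$ to a state $\tilde\omega$ on $\tilde X$. Several welds can be made at once if all the points are at mutual distance at least $20$. Because of the minus sign, a circle containing second strands may carry antiperiodic fields. On such circles only the free Hamiltonian will be used.

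\begin{proposition}\label{pr:weld}
Welding preserves locally finite kinetic energy. The function $k$ is unchanged at distance more than $3$ from the weld, and on either strand
\[
\int_{|y|\le3}k_{\tilde\omega}\le C\sum_{i=1,2}\int_{|y-y_i|\le6}k_\omega\,.
\]
If $X$ is compact, the weld is implemented by a unitary map between the Fock spaces of $X$ and $\tilde X$.
\end{proposition}

\begin{proof}
We have $\tilde\Phi=M\Phi$ and
\[
\epsilon_0\tilde\Phi+i\tilde\Pi=(M^*)^{-1}\big(\epsilon_0\Phi+i\Pi+D\Phi\big)\,.
\]
On $(-4,4)$ these expressions do not change if $\Phi$ and $\epsilon_0\Phi+i\Pi$ are multiplied by $\int_{-6}^6\zeta_y\,dy$. The estimate now follows from Proposition \ref{pr:M}, the boundedness of $M$ on $H^{-1}$ and Minkowski's inequality. For compact $X$ the image of the Fock vacuum is pure, and it is normal by Proposition \ref{pr:normal}. Hence the two irreducible representations are equivalent.
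\end{proof}

\begin{definition}
Let $\omega$ have locally finite kinetic energy and let $I=[a,b]\subset X$. The weld at $(b,a)$ {\bf closes} $I$ into a circle of length $|I|$ with periodic fields. The restriction of $\tilde\omega$ to this circle is a density matrix $\omega_I$. We call $S(\omega_I)$ the {\bf local entropy} of $\omega$ in $I$.
\end{definition}

The state $\omega_I$ agrees with $\omega$ on $(a+1,b-1)$ and depends only on $\omega$ on $(a-1,b+1)$. Closing commutes with space reflections. Indeed, $\theta'\mathsf AG$ commutes with the reflection $x\mapsto-x$ combined with the exchange of the two components, and $\cos\theta(-x)=\sin\theta(x)$.

\subsection{Interacting energy and additivity of the entropy}

From now on we put $r=100$. Circles, intervals to be closed and distances between cut points are at least $r$ long, except in the following auxiliary construction.

Let $Y$ consist of one point, or of two points at distance at least $r$. Close the intervals $[y-10,y+10]$, $y\in Y$. This gives a joint state $\hat\omega$ on one or two circles of length $20$, which agrees with $\omega$ on $\bigcup_{y\in Y}(y-9,y+9)$. By Propositions \ref{pr:normal} and \ref{pr:weld} it is normal, and
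\begin{equation}\label{eq:hat}
\hat\omega(H_0)\le C\int_{\dist(y,Y)\le20}k_\omega(y)\,dy\,.
\end{equation}
In particular \eqref{eq:wick} makes sense in every state of locally finite kinetic energy.

\begin{definition}
A state $\omega$ of locally finite kinetic energy has {\bf locally finite energy} if
\[
\E_\omega(B):=\int_{\dist(y,B)\le20}\Big(k_\omega(y)+\omega\big(|\wick{\phi^{2n}}(\zeta_y)|\big)\Big)dy
\]
is finite for every bounded set $B$. We write $\E_\omega(y)$ if $B=\{y\}$, and $T^{\mu\nu}_\omega(y):=\omega(T^{\mu\nu}(\zeta_y))$.
\end{definition}

\begin{proposition}\label{pr:energy}
The local energy has the following properties.
\begin{itemize}
\item[a)] (Local bound) If $W$ is $\wick{j_\pm^2}$ or $\wick Q$ with $\deg Q\le2n$, then $|\omega(W(\zeta_y))|\le C_W\,\E_\omega(y)$.
\item[b)] (Dominant energy condition) For $|v|<1$ and $\eta>0$,
\[
T^{00}_\omega(y)-vT^{01}_\omega(y)\ge-\eta\,\E_\omega(y)-C_\eta\,.
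\]
\item[c)] (Global bound) A state on a circle $X$ of length $L$ has locally finite energy if and only if it is normal with $\omega(H)<\infty$. In that case $\E_\omega(X)\le C\,\omega(H)+C'L$.
\item[d)] (Cost of a weld) If $0$ denotes the midpoint of the first strand of the weld at $(y_1,y_2)$, then $\E_{\tilde\omega}(0)\le C\,\E_\omega(\{y_1,y_2\})$.
\end{itemize}
\end{proposition}

\begin{proof}
$a)$ We compute in the state $\hat\omega$ with $Y=\{y\}$ and use \eqref{eq:hat}. The form $\wick{j_\pm^2}(\zeta_y)$ is bounded by $C(H_0+1)$, see Appendix \ref{ap:quadratic}. For large $A$ both $F^\pm=\wick{A\phi^{2n}\pm Q}(\zeta_y)$ are stable, and
\[
|\wick Q(\zeta_y)|\le A\,|\wick{\phi^{2n}}(\zeta_y)|+(F^+)_-+(F^-)_-\,.
\]
Now apply (F1).

$b)$ We have $T^{00}-vT^{01}=\frac{1-v}4\wick{j_+^2}+\frac{1+v}4\wick{j_-^2}+\wick U$. On the auxiliary circle each of the three terms, smeared with $\zeta_y$, is bounded below by $-\eta H_0-C_\eta$. This follows from \eqref{eq:qei} for the first two and from (F1) for the third. The claim follows from \eqref{eq:hat}.

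$c)$ If $\omega$ has locally finite energy, then it is normal with $\omega(H)<\infty$, by Proposition \ref{pr:normal} and the proof of $a)$. Conversely, let $\omega(H)<\infty$. If $Q$ is bounded below and $\deg Q\le2n$, then (F1), \eqref{eq:hat} and Proposition \ref{pr:normal} give
\begin{equation}\label{eq:linear}
\int_X\omega\big((\wick Q(\zeta_y))_-\big)\,dy\le\eta\,\omega(H_0)+C_\eta L\,,\qquad\text{hence}\qquad\eta H_0+\wick Q(1)\ge-C_\eta L\,.
\end{equation}
Taking $Q=CP-z^{2n}$ with $C$ large, we get $H_0+\wick{\phi^{2n}}(1)\le CH+C'L$. Taking $Q=P$ we get $H_0\le2H+C'L$. The claim follows from these bounds, \eqref{eq:linear} and the identity
\[
\int_X|\wick{\phi^{2n}}(\zeta_y)|\,dy=\wick{\phi^{2n}}(1)+2\int_X(\wick{\phi^{2n}}(\zeta_y))_-\,dy\,.
\]

$d)$ The kinetic part is covered by Proposition \ref{pr:weld}, and the potential part is unchanged for $|y|>2$. Let $|y|\le2$ and $g=\int_{-6}^6\zeta_{y'}\,dy'$. In Appendix \ref{ap:stable} we check that, for large $A$, the variables
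\begin{equation}\label{eq:Fpm}
F^\pm=A\sum_{i=1,2}\wick{\phi_i^{2n}}(g)\pm\wick{\tilde\phi_1^{2n}}(\zeta_y)
\end{equation}
are stable on the two auxiliary circles around $Y=\{y_1,y_2\}$, uniformly in $y$. We conclude as in $a)$.
\end{proof}

Items $a)$ and $d)$ show that closing an interval changes its energy and momentum only by boundary terms:
\begin{equation}\label{eq:closing}
\omega_I(H)=\int_IT^{00}_\omega\,dy+O(\E_\omega(\partial I))\,,\qquad
\omega_I(\Mom)=\int_IT^{01}_\omega\,dy+O(\E_\omega(\partial I))\,.
\end{equation}
The same holds for each density $W$ in $a)$. The entropy behaves in a similar way.

\begin{proposition}\label{pr:additive}
Let $\rho$ be a state of finite energy on a circle. Let $I_1,\dots,I_N$ be disjoint arcs, with all arcs and gaps of length at least $r$, and let $B$ be the union of the gaps. The joint state $\rho_{I_1\dots I_N}$ of the closed arcs satisfies
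\[
|S(\rho)-S(\rho_{I_1\dots I_N})|\le C\sqrt{|B|\,\E_\rho(B)}\,.
\]
In particular $S(\rho)\le\sum_iS(\rho_{I_i})+C\sqrt{|B|\,\E_\rho(B)}$.
\end{proposition}

\begin{proof}
Closing all the arcs joins the gaps into one further circle, of length $|B|$. By Proposition \ref{pr:weld} the state on the $N+1$ circles is unitarily equivalent to $\rho$. By Propositions \ref{pr:normal} and \ref{pr:weld} its marginal $\rho'$ on the last circle satisfies $\rho'(H_0)\le C\E_\rho(B)$. The difference of the two entropies is at most $S(\rho')$, which we bound by \eqref{eq:free-entropy}.
\end{proof}

Finally we introduce the dynamics. On a circle let $\rho^t=e^{-itH}\rho\,e^{itH}$. If $\omega$ has locally finite energy on the line, we define $\omega^t$ on each bounded interval as the restriction of $(\omega_I)^t$ for sufficiently large $I$. By (F4) this does not depend on $I$; it is the usual $P(\phi)_2$ dynamics without cutoffs. By Proposition \ref{pr:energy} the state $\omega^t$ again has locally finite energy. In Appendix \ref{ap:conservation} we prove the {\bf conservation laws}
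\begin{equation}\label{eq:conservation}
\int_a^b\big(T^{0\nu}_{\omega^t}(y)-T^{0\nu}_\omega(y)\big)dy=\int_0^t\big(T^{1\nu}_{\omega^{t'}}(a)-T^{1\nu}_{\omega^{t'}}(b)\big)dt'\,,\qquad\nu=0,1\,,
\end{equation}
for states of finite energy on circles. They then hold on the line as well.

\section{Thermodynamic limits}

\subsection{The equation of state}

We need to compare circles of different lengths. In Appendix \ref{ap:dilation} we show that a dilation identifies the Fock spaces of the circles of lengths $\lambda L$ and $L$, and that it preserves the form domain of $H$. It maps the momentum of the first circle to $\lambda^{-1}\Mom$ and its Hamiltonian to
\begin{equation}\label{eq:dilation}
H(\lambda)=\frac1\lambda\Big(\tfrac14\wick{j_+^2+j_-^2}(1)+\frac{m^2L}{8\pi}\Big)+\lambda\Big(\wick{e^{(\log\lambda)\partial^2/4\pi}U}(1)-\frac{m^2L}{8\pi}\Big)\,.
\end{equation}
Note that $H(1)=H$ and $H'(1)=-T^{11}(1)$.

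The next proposition is the Lorentz transformation law of the partition function. For $u=0$ its proof is the argument of H{\o}egh-Krohn \cite{HK} based on Nelson's symmetry.

\begin{proposition}\label{pr:pressure}
There is a function $p$ on $(0,\infty)$, the {\bf pressure}, such that for $|u|<b$
\begin{equation}\label{eq:psi}
\psi(b,u):=\lim_{L\to\infty}\frac1L\log\Tr e^{-bH+u\Mom}=b\;p\Big(\frac1{\sqrt{b^2-u^2}}\Big)\,.
\end{equation}
It is real analytic, convex and bounded below. Moreover $p'>0$, and $p(T)/T^2\to\pi/6$ as $T\to\infty$.
\end{proposition}

\begin{proof}
For $\mathrm{Re}\,b>|\mathrm{Re}\,u|$ let $Z(L,b,u)=\Tr e^{-bH+u\Mom}$ on the circle of length $L$, where now $L>0$ is arbitrary. Let $Z_0$ be the same trace for $P=0$. By (F2) and (F3) both are holomorphic in $(b,u)$. By reflection symmetry they are even in $u$.

\emph{Step 1: Euclidean symmetry.} For real $b$ and $v$ the Feynman--Kac formula reads
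\[
\frac{Z(L,b,iv)}{Z_0(L,b,iv)}=\mathbb E\exp\Big(-\int_{\R^2/\Gamma}\wick{P(\varphi)}\Big)\,.
\]
Here $\Gamma$ is the lattice generated by $(0,L)$ and $(b,v)$, and $\varphi$ is the Gaussian field with covariance $C_\Gamma=(m^2-\Delta)^{-1}$ on the torus $\R^2/\Gamma$. The proof for $v=0$ \cite{HK} applies unchanged, because $e^{iv\Mom}$ only translates the final field configuration before it is identified with the initial one.

By \eqref{eq:wick}, the Wick powers in this formula are those of $C_\Gamma$, reordered by the constant $(C_\Gamma-C_{\R^2})(x,x)$. So the right-hand side is invariant under isometries of $\Gamma$. Take the direction of $(b,v)$ as the new space direction. For imaginary $u=iv$ we obtain
\begin{equation}\label{eq:modular}
\frac{Z(L,b,u)}{Z_0(L,b,u)}=\frac{Z(\beta,Lb/\beta,Lu/\beta)}{Z_0(\beta,Lb/\beta,Lu/\beta)}\,,\qquad\beta=\sqrt{b^2-u^2}\,.
\end{equation}

\emph{Step 2: analytic continuation.} We claim that $Z$ extends holomorphically in all three variables near each real point $(L_0,b_0,u_0)$. The form $A=bH(\lambda)-u\lambda^{-1}\Mom$ on the circle of length $L_0$ is holomorphic in $(\lambda,b,u)$ and bounded by $H$. By (F3), $\mathrm{Re}\,A\ge cH-C$ with $c>0$ in a complex neighbourhood of $(1,b_0,u_0)$.

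Let $A_N$ be the compressions of $A$ to finite-dimensional subspaces increasing to $\D$, which is a core of $H$ by Appendix \ref{ap:conservation}. In an orthonormal basis in which $A_N$ is triangular, Peierls' inequality gives
\[
|\Tr e^{-A_N}|\le\Tr e^{-\mathrm{Re}\,A_N}\le\Tr e^{C-cH}\,.
\]
For real parameters $\Tr e^{-A_N}\to Z(\lambda L_0,b,u)$ by the min-max principle. Vitali's theorem proves the claim. For real length and complex $(b,u)$ the extension coincides with the trace, since both are holomorphic in $(b,u)$. The same holds for $Z_0$.

It follows that both sides of \eqref{eq:modular} are real analytic in $u\in(-b,b)$ and have the same Taylor series at $u=0$. So \eqref{eq:modular} holds on the whole interval.

\emph{Step 3: the limit.} By (F3) the lowest eigenvalue of $bH-u\Mom$ on the circle of length $\beta$ is $bE_\beta$. Hence $L^{-1}$ times the logarithm of the right-hand side of \eqref{eq:modular} tends to $-\frac b\beta(E_\beta-\kappa_\beta)$. For the free field, a shift of the rapidity gives
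\[
\lim_{L\to\infty}\frac{\log Z_0(L,b,u)}L=-\int\log\big(1-e^{-b\epsilon_k+uk}\big)\frac{dk}{2\pi}=-\frac b\beta\int\log\big(1-e^{-\beta\epsilon_k}\big)\frac{dk}{2\pi}=:b\,p_0(1/\beta)\,.
\]
This proves \eqref{eq:psi} with $p(1/\beta)=p_0(1/\beta)-(E_\beta-\kappa_\beta)/\beta$.

\emph{Step 4: properties of $p$.} By \eqref{eq:dilation} and (F2), $E_\beta$ and $\kappa_\beta$ are simple isolated eigenvalues of holomorphic families of type (B). So $p$ is real analytic \cite{Kato}. Since $p(T)=\lim L^{-1}\sup_\rho(TS(\rho)-\rho(H))$, it is convex and nondecreasing. Testing with the Fock vacuum shows that it is bounded below.

By \eqref{eq:linear}, $H\ge(1-\eta)H_0-C_\eta L$, and so $\limsup p(T)/T^2\le\pi/6$. For the lower bound we test with the Gaussian state in which the modes $|k|>\eta T$ have temperature $T$ and the others are in their ground state. As $L\to\infty$ its expectation of $\wick{\phi^2}$ tends to
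\[
\int_{|k|>\eta T}\frac{dk}{2\pi\epsilon_k(e^{\epsilon_k/T}-1)}\,,
\]
which is bounded uniformly in $T$. The same is then true for the expectation of $\wick P$. Therefore
\[
p(T)\ge-T\int_{|k|>\eta T}\log\big(1-e^{-\epsilon_k/T}\big)\frac{dk}{2\pi}-C_\eta\,,
\]
and $p(T)/T^2\to\pi/6$. Finally, if $p'(T_0)=0$ then $p$ is constant on $(0,T_0]$. By analyticity it would be constant everywhere, which is not the case.
\end{proof}

The equilibrium entropy and energy densities at temperature $T=1/\beta$ are $s=p'(T)$ and $e=Ts-p$. The {\bf thermodynamic entropy} at energy density $w$ and momentum density $q$ is
\begin{equation}\label{eq:thermo-entropy}
\mathfrak s(w,q):=\inf_{|u|<b}\big(bw-uq+\psi(b,u)\big)\in[-\infty,\infty)\,.
\end{equation}
By \eqref{eq:psi} it is determined by the function $p$ alone.

\subsection{Homogeneous states}

A state on the line is called {\bf homogeneous} if it is translation invariant and has locally finite energy. Its densities $T^{\mu\nu}$ are constants.

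\begin{proposition}\label{pr:limits}
Let $\rho_i$ be rotation-invariant states on circles of lengths $L_i\to\infty$, with $\rho_i(H)/L_i$ bounded. A subsequence converges, in norm on every bounded interval, to a homogeneous state $\nu$. Along any such subsequence, for $|I|\ge r$ and $|v|\le1$,
\[
S(\nu_I)\ge|I|\limsup_i\frac{S(\rho_i)}{L_i}-C\,,\qquad
T^{00}_\nu-vT^{01}_\nu\le\liminf_i\frac{\rho_i(H-v\Mom)}{L_i}\,,
\]
where $C$ does not depend on $I$.
\end{proposition}

\begin{proof}
By rotation invariance and Proposition \ref{pr:energy} $c)$, $\E_{\rho_i}(y)$ is bounded uniformly in $i$ and $y$. By \eqref{eq:closing}, for fixed $I$ the states $(\rho_i)_I$ have bounded energy, so they lie in a set which is compact in trace norm. A diagonal argument over an exhausting sequence of intervals gives the subsequence and the state $\nu$. Its energy is locally finite by lower semicontinuity. By compactness $(\rho_i)_I\to\nu_I$ in trace norm for every $I$, and the entropies converge as well.

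Place $N_i=\lfloor L_i/(|I|+r)\rfloor$ translates of $I$ on the $i$-th circle, with gaps of length at least $r$. The gaps have total length at most $(N_i+1)r+|I|$. Proposition \ref{pr:additive} gives $S(\rho_i)\le N_iS((\rho_i)_I)+C(N_i+|I|)$, and the first inequality follows.

For $|v|<1$ the operator $H-v\Mom$ is bounded below, so $\nu_I(H-v\Mom)\le\liminf(\rho_i)_I(H-v\Mom)$. We apply \eqref{eq:closing} to both sides, divide by $|I|$ and let $|I|\to\infty$. The case $|v|=1$ follows by continuity, since $\rho_i(\Mom)/L_i$ is bounded.
\end{proof}

Let $\nu$ be homogeneous. The rotation averages of $\nu_I$ converge to $\nu$ as $|I|\to\infty$, and their entropy is at least $S(\nu_I)$. So Proposition \ref{pr:limits} shows that the {\bf entropy density} $s(\nu)=\lim_{|I|\to\infty}S(\nu_I)/|I|$ exists.

Let $\gamma_{\beta,L}$ be the Gibbs state of $H$ on the circle of length $L$. By \eqref{eq:closing} and \eqref{eq:psi} the {\bf relative entropy per unit length} also exists:
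\begin{equation}\label{eq:relative}
s(\nu|\beta):=\lim_{|I|\to\infty}\frac1{|I|}\Tr\nu_I\big(\log\nu_I-\log\gamma_{\beta,|I|}\big)=\beta\big(T^{00}_\nu+p(1/\beta)\big)-s(\nu)\ \ge0\,.
\end{equation}
It is a non-perturbative counterpart of the density introduced in \cite{DFP}, and it is defined for all homogeneous states.

By an {\bf equilibrium state} $\omega_\beta$ we mean any limit point of $\gamma_{\beta,L}$ as $L\to\infty$. We refer to \cite{HK,GeJ} for the thermal states of the model; their uniqueness is not needed here.

\begin{proposition}\label{pr:equilibrium}
Equilibrium states exist for every $\beta>0$. They are homogeneous, stationary and reflection invariant, and they satisfy
\[
T^{00}_{\omega_\beta}=e\,,\qquad T^{01}_{\omega_\beta}=0\,,\qquad T^{11}_{\omega_\beta}=p\,,\qquad s(\omega_\beta)=s\,.
\]
\end{proposition}

\begin{proof}
The function $\log Z(L,\beta,0)$ is convex in $\beta$ and $\psi$ is differentiable. Hence $\gamma_{\beta,L}(H)/L\to e$ and $S(\gamma_{\beta,L})/L\to s$. Proposition \ref{pr:limits} gives existence and homogeneity, together with $T^{00}_{\omega_\beta}\le e$ and $s(\omega_\beta)\ge s$. Stationarity passes to the limit by (F4). So does reflection invariance, which implies $T^{01}_{\omega_\beta}=0$.

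By \eqref{eq:closing}, applied to each term of \eqref{eq:dilation}, the limit $h(\lambda)=\lim|I|^{-1}(\omega_\beta)_I(H(\lambda))$ exists and is smooth in $\lambda$. It satisfies $h(1)=T^{00}_{\omega_\beta}$ and $h'(1)=-T^{11}_{\omega_\beta}$. The Gibbs inequality with $A=\beta H(\lambda)$ gives
\[
s\le s(\omega_\beta)\le\beta\big(h(\lambda)+\lambda p\big)\,.
\]
At $\lambda=1$ the right-hand side is at most $\beta(e+p)=s$. So $s(\omega_\beta)=s$ and $h(1)=e$. Moreover $\lambda=1$ is a minimum of the right-hand side, whence $h'(1)=-p$.
\end{proof}

\section{Entropy production}

Fix $T_L>T_R>0$ and equilibrium states $\omega_L,\omega_R$ at the inverse temperatures $\beta_L=1/T_L$ and $\beta_R=1/T_R$. Equilibrium quantities carry the corresponding subscript.

\begin{definition}
A {\bf two-temperature state} is a state $\omega$ of locally finite energy on the line whose restriction to $(-\infty,-a)\cup(a,\infty)$, for some $a>0$, is the product of $\omega_L$ on the left and $\omega_R$ on the right. The mean {\bf heat current}, {\bf momentum current} and {\bf entropy production} are
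\[
J(t)=\frac1t\int_0^tT^{01}_{\omega^{t'}}(0)\,dt'\,,\qquad
\Theta(t)=\frac1t\int_0^tT^{11}_{\omega^{t'}}(0)\,dt'\,,\qquad
\sigma(t)=(\beta_R-\beta_L)J(t)\,.
\]
\end{definition}

Such states exist. Take $\omega_L\otimes\omega_R$ on two lines, weld at the two origins and keep the first strand. The result has locally finite energy by Proposition \ref{pr:energy} $d)$.

The state in $[-a,a]$ is otherwise arbitrary. Since $a$ is arbitrary too, the currents could be measured at any other fixed point. By \eqref{eq:conservation}, $tJ(t)$ is the energy transferred from left to right, so $\sigma$ is the entropy production of \cite{Ruelle,JP01} in its Clausius form.

In this section constants may depend on $\omega$. For large $t$ put
\[
z=t+a+r\,,\qquad\Lambda=[-z,z]\,.
\]
For $0\le t'\le t$, by (F4), $\omega^{t'}$ agrees with $\omega_R$ on $(z-r,\infty)$ and with $\omega_L$ on $(-\infty,-z+r)$. Write $\omega^{t'}_\Lambda$ for the state obtained from $\omega^{t'}$ by closing $\Lambda$. Equations \eqref{eq:closing} and \eqref{eq:conservation} and Proposition \ref{pr:equilibrium} give
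\begin{equation}\label{eq:cone}
\omega^{t'}_\Lambda(H)=t(e_L+e_R)+O(1)\,,\qquad\omega^{t'}_\Lambda(\Mom)=t'(p_L-p_R)+O(1)\,.
\end{equation}
We first prove the second law: to leading order, the entropy in $\Lambda$ cannot fall below its initial value.

\begin{proposition}\label{pr:second-law}
As $t\to\infty$, uniformly in $0\le t'\le t$,
\[
S(\omega^{t'}_\Lambda)\ge t(s_L+s_R)-o(t)\,.
\]
\end{proposition}

\begin{proof}
We embed the problem into a closed system. Take $\omega$ on one line and an independent copy of its mirror image on a second line. Make two welds, each joining the point $3t$ of one line to the point $-3t$ of the other. The two copies of $[-3t,3t]$ then form a circle of length $12t$. Let $\rho$ be the state on this circle. It has its two junctions at $0$ and $6t$ and its two welds at $\pm3t$. By Proposition \ref{pr:energy} $d)$, $\E_\rho(y)$ is bounded uniformly in $y$ and $t$.

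Consider the arcs $[a+r,3t-r]$ and $[-3t+r,-a-r]$ and their two mirror images in the second copy. After closing, they are in a product state. Each factor comes from $\omega_L$ or $\omega_R$, and the gaps have bounded length. Propositions \ref{pr:additive} and \ref{pr:equilibrium} give
\begin{equation}\label{eq:initial-entropy}
S(\rho^{t'})=S(\rho)=6t(s_L+s_R)+o(t)\,.
\end{equation}

By (F4), $\rho^{t'}$ agrees with $\omega^{t'}$ on $(-2t+1,2t-1)$, and with its mirror image on the opposite arc. At time $t'$ we use four other arcs: $\Lambda$, its mirror image $\Lambda+6t$, $I_R=[z+r,6t-z-r]$ and $I_L=-I_R$. The first two both have local entropy $S(\omega^{t'}_\Lambda)$.

The four gaps have length $r$, and their neighbourhoods are in equilibrium during the whole time interval $[0,t]$. In particular no energy crosses the ends of $I_R$. By \eqref{eq:conservation} and \eqref{eq:closing}, $(\rho^{t'})_{I_R}$ has energy $4te_R+O(1)$. By \eqref{eq:gibbs} with $A=\beta_RH$, its entropy is at most $4t\beta_R(e_R+p_R)+o(t)=4ts_R+o(t)$. The same argument applies to $I_L$. Proposition \ref{pr:additive} now gives
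\[
S(\rho^{t'})\le2S(\omega^{t'}_\Lambda)+4t(s_L+s_R)+o(t)\,.
\]
Comparison with \eqref{eq:initial-entropy} finishes the proof.
\end{proof}

\begin{theorem}\label{th:main}
Let $m>0$, let $P$ be any real polynomial of even positive degree with positive leading coefficient, and let $\omega$ be a two-temperature state with $T_L>T_R>0$. Then $J(t)$ and $\Theta(t)$ stay bounded as $t\to\infty$, and every limit point $(J,\Theta)$ has the following properties.
\begin{itemize}
\item[a)] (Entropy inequality)
\begin{equation}\label{eq:main}
\mathfrak s(e_L-J,\;p_L-\Theta)+\mathfrak s(e_R+J,\;\Theta-p_R)\ \ge\ s_L+s_R\,.
\end{equation}
\item[b)] (Ballistic transport) We have $0<J_*\le J\le e_L-e_R-J_*$, where
\[
J_*=\frac1{\beta_R-\beta_L}\cdot\frac{(p_L-p_R)^2}{2\,(T_L^2s_L+T_R^2s_R)}\,.
\]
In particular $\liminf_{t\to\infty}\sigma(t)>0$, with the bound \eqref{eq:intro1}.
\item[c)] (Universality) As $T_L\to\infty$, uniformly in $T_R\in(0,T_L)$, in $\omega$ and in the limit point,
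\[
J=\frac\pi{12}(T_L^2-T_R^2)+o(T_L^2)\,,\qquad\Theta=\frac\pi{12}(T_L^2+T_R^2)+o(T_L^2)\,.
\]
\end{itemize}
\end{theorem}

\begin{proof}
$a)$ Put $z'=z-r/2$. The state is in equilibrium near $\pm z'$ up to time $t$. So \eqref{eq:conservation} gives, up to errors $O(1)$,
\begin{equation}\label{eq:balance}
\begin{aligned}
\int_0^{z'}T^{00}_{\omega^t}&=t\big(e_R+J(t)\big)\,,&\qquad\int_0^{z'}T^{01}_{\omega^t}&=t\big(\Theta(t)-p_R\big)\,,\\
\int_{-z'}^0T^{00}_{\omega^t}&=t\big(e_L-J(t)\big)\,,&\int_{-z'}^0T^{01}_{\omega^t}&=t\big(p_L-\Theta(t)\big)\,.
\end{aligned}
\end{equation}
By \eqref{eq:cone} and Proposition \ref{pr:energy} $c)$, applied to $\omega^t_\Lambda$,
\begin{equation}\label{eq:total}
\int_{-z'}^{z'}\E_{\omega^t}(y)\,dy\le Ct\,.
\end{equation}
Together with Proposition \ref{pr:energy} $a)$, this shows that $J(t)$ and $\Theta(t)$ are bounded.

We have no useful bound on the local energy at the origin, so we cut a little to either side of it. By \eqref{eq:total} there are points $y_\pm$ with $\sqrt t\le\pm y_\pm\le2\sqrt t$ and $\E_{\omega^t}(y_\pm)\le C\sqrt t$. Let $I_-=[-z',y_-]$ and $I_+=[y_+,z']$. We apply Proposition \ref{pr:additive} to $\omega^t_\Lambda$ and these two arcs. The gaps have length $O(\sqrt t)$ and energy $O(t)$. With Proposition \ref{pr:second-law} we obtain
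\begin{equation}\label{eq:split}
S(\omega^t_{I_-})+S(\omega^t_{I_+})\ge S(\omega^t_\Lambda)-Ct^{3/4}\ge t(s_L+s_R)-o(t)\,.
\end{equation}

Fix $|u|<b$. By \eqref{eq:gibbs}, \eqref{eq:closing} and \eqref{eq:psi},
\[
S(\omega^t_{I_+})\le\int_{y_+}^{z'}\big(bT^{00}_{\omega^t}-uT^{01}_{\omega^t}\big)dy+t\,\psi(b,u)+o(t)\,.
\]
By Proposition \ref{pr:energy} $b)$ and \eqref{eq:total}, the integral of the same function over $[0,y_+]$ is at least $-C\eta t-C_\eta\sqrt t$ for every $\eta>0$. We may therefore replace $y_+$ by $0$ at the cost of another $o(t)$. By \eqref{eq:balance},
\[
S(\omega^t_{I_+})\le t\big[\,b(e_R+J(t))-u(\Theta(t)-p_R)+\psi(b,u)\big]+o(t)\,.
\]
In the same way, for any $|u'|<b'$,
\[
S(\omega^t_{I_-})\le t\big[\,b'(e_L-J(t))-u'(p_L-\Theta(t))+\psi(b',u')\big]+o(t)\,.
\]
We insert these bounds into \eqref{eq:split}, divide by $t$, pass to the limit point and minimize over the four parameters. This gives \eqref{eq:main}.

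\bigskip
$b)$ If we choose $u'=u$, the unknown $\Theta$ drops out:
\begin{equation}\label{eq:reduced}
b'(e_L-J)+b(e_R+J)-u(p_L-p_R)+\psi(b',u)+\psi(b,u)\ge s_L+s_R\,.
\end{equation}
Take $b'=b_L$ and $b=b_R$, where $b_i=(\beta_i^2+u^2)^{1/2}$ for $i=L,R$. By \eqref{eq:psi} we have $\psi(b_i,u)=b_ip_i$. Since $e_i+p_i=T_is_i$ and $b_i-\beta_i\le\frac12u^2T_i$, we find
\[
(b_R-b_L)J\ \ge\ u(p_L-p_R)-\sum_{i=L,R}(b_i-\beta_i)T_is_i\ \ge\ u(p_L-p_R)-\frac{u^2}2\big(T_L^2s_L+T_R^2s_R\big)\,.
\]
The maximum of the right-hand side over $u$ is $(\beta_R-\beta_L)J_*$. It is strictly positive because $p'>0$. Since $0<b_R-b_L\le\beta_R-\beta_L$, we conclude that $J\ge J_*$. Exchanging $b$ and $b'$ in \eqref{eq:reduced} replaces $J$ by $e_L-e_R-J$, and this gives the upper bound.

\bigskip
$c)$ Adding a constant to $P$ changes neither $J$ nor the assertion, so we may assume $p(0+)=0$. Letting $(b,u)\to\infty$ along rays in \eqref{eq:thermo-entropy} shows that $\mathfrak s(w,q)=-\infty$ unless $|q|\le w$. Hence \eqref{eq:main} implies
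\[
|p_L-\Theta|\le e_L-J\,,\qquad|\Theta-p_R|\le e_R+J\,.
\]
Since $p$ is convex and $p(T)\sim\frac\pi6T^2$, we also have $p'(T)\sim\frac\pi3T$. In particular $J$ and $\Theta$ are $O(T_L^2)$.

It is therefore enough to consider a sequence with $T_L\to\infty$ along which $T_R/T_L\to\vartheta\in[0,1]$, and along which $J$ and $\Theta$, measured in units of $\frac\pi6T_L^2$, converge to $\hat J$ and $\hat\Theta$. In these units $e_L,p_L\to1$ and $e_R,p_R\to\vartheta^2$. Moreover $T_L(s_L+s_R)\to2+2\vartheta$ and $T_L\psi(b/T_L,u/T_L)\to b/(b^2-u^2)$.

We use the parameters $(b,u)/T_L$ and $(b',u')/T_L$ in \eqref{eq:main}, pass to the limit and then minimize. For $|q|\le w$,
\[
\inf_{|u|<b}\Big(bw-uq+\frac b{b^2-u^2}\Big)=\sqrt{w+q}+\sqrt{w-q}\,.
\]
With $\xi_\pm=\hat\Theta\pm\hat J$ the result is
\[
\Big(\sqrt{\xi_+}+\sqrt{2-\xi_+}\Big)+\Big(\sqrt{\xi_-}+\sqrt{2\vartheta^2-\xi_-}\Big)\ \ge\ 2+2\vartheta\,.
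\]
The first bracket is at most $2$, with equality only at $\xi_+=1$. The second is at most $2\vartheta$, with equality only at $\xi_-=\vartheta^2$. Hence $\hat J=\frac12(1-\vartheta^2)$ and $\hat\Theta=\frac12(1+\vartheta^2)$.
\end{proof}

\remark The proof of $c)$ uses only the asymptotic form of the pressure. Suppose that $p(T)-p(0+)\sim\frac{\pi c}6T^2$ as $T\to0$, with $c>0$. The same argument then gives $J=\frac{\pi c}{12}(T_L^2-T_R^2)+o(T_L^2)$ as $T_L\to0$. This hypothesis is expected to hold at the critical point of $\phi^4_2$, with $c=\frac12$; we do not prove it. The dynamical statement is in any case reduced to a static one.

\bigskip

We turn to steady states. Let $\alpha_x$ denote the space translations, and consider the averages over the light cone
\[
\nu_t:=\frac1{2t^{3/2}}\int_{t-\sqrt t}^tdt'\int_{-t}^tdx\ \omega^{t'}\circ\alpha_x\,.
\]
The current is an unbounded observable. It could in principle be carried by rare excitations of higher and higher energy, and so disappear in a limit state. The second law excludes a total loss of this kind.

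\begin{theorem}\label{th:ness}
Every weak$^*$ limit point $\nu$ of $\nu_t$, as $t\to\infty$, is homogeneous and stationary, and
\[
T^{01}_\nu\ \ge\ \tfrac12\,s_R\,(T_L-T_R)\ >\ 0\,.
\]
Moreover $s(\nu|\beta)>0$ for every $\beta>0$.
\end{theorem}

\begin{proof}
Let $\rho_t$ be the average of $\omega^{t'}_\Lambda$ over $t'\in[t-\sqrt t,t]$ and over all rotations of the circle. On each bounded interval $\|\rho_t-\nu_t\|=O(1/t)$. The circle has length $2t+O(1)$. By \eqref{eq:cone}, the energy and momentum of $\rho_t$ per unit length tend to $\frac12(e_L+e_R)$ and $\frac12(p_L-p_R)$. By concavity and Proposition \ref{pr:second-law}, its entropy per unit length is at least $\frac12(s_L+s_R)-o(1)$.

By Proposition \ref{pr:limits}, $\nu$ is homogeneous and is the limit of a sequence $\nu_{t_i}$ in norm on bounded intervals. Evolving $\nu_t$ for a time $t_0$ changes it by at most $2|t_0|/\sqrt t$ in norm, so $\nu$ is stationary by (F4). The same proposition gives
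\[
s(\nu)\ge\tfrac12(s_L+s_R)\,,\qquad T^{00}_\nu-T^{01}_\nu\le\tfrac12(e_L+e_R-p_L+p_R)\,.
\]
By \eqref{eq:relative} at $\beta=\beta_L$, the first inequality implies $T^{00}_\nu\ge\frac12T_L(s_L+s_R)-p_L$. We subtract the second and use $e_i+p_i=T_is_i$. This gives the bound on $T^{01}_\nu$.

Finally, \eqref{eq:gibbs} with $A=\beta H-u\Mom$ yields $s(\nu|\beta)\ge uT^{01}_\nu-\psi(\beta,u)+\psi(\beta,0)$. By \eqref{eq:psi} the last two terms are together $O(u^2)$, so the right-hand side is positive for small $u>0$.
\end{proof}

\section{Conclusion}

In every $P(\phi)_2$ model, two half-lines at different temperatures exchange heat at a mean rate which does not decay, and they produce entropy at a strictly positive rate. The bounds involve only the equilibrium pressure, and they determine the current to leading order at high temperature. For these models this gives non-perturbative answers to the questions of \cite{DFP} about a more general entropy and a second law, together with quantitative control of the energy flux. The steady states obtained have a strictly positive relative entropy per unit length with respect to the Gibbs states at every temperature.

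Three questions remain open. The first is the convergence of $J(t)$ and its exact value, which should be given by relativistic hydrodynamics and presumably requires ergodic properties of the dynamics. The second is whether time averages of the state at a fixed position, without the spatial average of Theorem \ref{th:ness}, have locally normal limits which carry the current. The third is Doyon's inequality with its full constant.

Section 4 uses only causality, the conservation laws, the welding estimates and the equation of state. The argument should therefore extend to other theories for which a weld of bounded energy cost can be constructed.

\appendix

\section{The stress-energy tensor on a circle}

\subsection{Quadratic fields}\label{ap:quadratic}

On the circle of length $L$,
\[
j_\pm(x)=L^{-1/2}\sum_k\big(-i\,w_\pm(k)\,a_ke^{ikx}+\text{h.c.}\big)\,,\qquad w_\pm(k)=\frac{\epsilon_k\pm k}{\sqrt{2\epsilon_k}}\,.
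\]
Here $w_\pm^2\le2\epsilon$, and $w_\pm(k)=O(|k|^{-3/2})$ as $k\to\mp\infty$.

Let $f$ be real and smooth, and put $\hat f(\xi)=\int fe^{-i\xi x}dx$. Up to a constant times $\int f$, the form $\wick{j_\pm^2}(f)$ is the sum of $d\Gamma(h)$, with $h=2w_\pm fw_\pm$, and of pair creation and annihilation terms with kernel $-L^{-1}\hat f(k+q)w_\pm(k)w_\pm(q)$. This kernel is square summable. Moreover $\pm h\le C\epsilon$ and $h^2\le C\epsilon^2$. Hence $\wick{j_\pm^2}(f)$ is bounded by $C(H_0+1)$, both as a form and as an operator. Mollification multiplies $w_\pm$ by bounded factors which tend to $1$. This gives the convergence of expectation values in \eqref{eq:wick}.

Next we prove
\begin{equation}\label{eq:qei}
\wick{j_\pm^2}(\zeta_y)\ge-\eta H_0-C_\eta\qquad\text{for every }\eta>0\,,
\end{equation}
by the standard argument for quantum energy inequalities \cite{FE}. Let $g$ be real and smooth, and let $e_k=L^{-1/2}e^{ikx}$. With Fock normal ordering, Parseval's identity gives, as forms on $\D$,
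\[
\wick{j_\pm^2}(g^2)=\sum_k\wick{j_\pm(ge_k)^*j_\pm(ge_k)}\,.
\]
The summand is even in $k$, and it is bounded below by $-\|j_\pm(ge_k)\Omega\|^2$. For one of the two signs of $k$ this quantity is $O(|k|^{-3})$. So the sum is bounded below. Now take $g^2=\zeta_y+\eta$ and use $\wick{j_\pm^2}(1)\le C(H_0+1)$.

\subsection{Conservation laws}\label{ap:conservation}

We claim that, as forms on $\D$,
\begin{equation}\label{eq:commutator}
i[H,T^{0\nu}(f)]=T^{1\nu}(f')\,.
\end{equation}
We may compute with Fock normal ordering, because reordering commutes with differentiation of $P$ and because $\int f'=0$. For $P=0$ the identity follows from the Klein--Gordon equation. The terms linear in $P$ are computed by Wick's theorem, and the term quadratic in $P$ vanishes.

Single contractions reproduce the classical Poisson brackets. They cancel for $\nu=0$ and give $-\wick P(f')$ for $\nu=1$. For the double contractions put $v_k=k/\epsilon_k$. Then
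\[
\big(\Omega,\wick{\phi(x)^2}\,\wick{j_\pm^2}(f)\,\Omega\big)=-\frac1{2L^2}\sum_{k,q}(1\pm v_k)(1\pm v_q)\hat f(k+q)e^{i(k+q)x}\,,
\]
and the sum converges absolutely. Its imaginary part comes from the terms $\pm(v_k+v_q)$. At fixed $\xi=k+q$ the sum telescopes: $L^{-1}\sum_k(v_k-v_{k-\xi})=\xi/\pi$. Hence
\[
\big(\Omega,\,i[\wick{\phi(x)^2},\wick{j_\pm^2}(f)]\,\Omega\big)=\mp\frac1\pi f'(x)\,.
\]
The double contractions in $i[\wick P(1),\wick{j_\pm^2}(f)]$ therefore equal $\mp\frac1{2\pi}\wick{P''}(f')$. They cancel for $\nu=0$ and give $-\frac1{4\pi}\wick{P''}(f')$ for $\nu=1$. This proves \eqref{eq:commutator}.

Let $\D_1=D(H_0)\cap L^4$, with the sum of the two norms. The operators $H$ and $T^{\mu\nu}(f)$ are continuous from $\D_1$ to $L^2$. The space $\D$ is dense in $\D_1$. Indeed, $e^{-\tau H_0}\to1$ strongly on $\D_1$ as $\tau\to0$, the operator $e^{-\tau H_0}$ is continuous from $L^4$ to $\D_1$ and preserves $\D$, and $\D$ is dense in $L^4$. So \eqref{eq:commutator} extends to $\D_1$.

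If $\Psi$ is an eigenvector of $H$, then $\Psi\in L^4$ by (F2). So $\wick P(1)\Psi\in L^2$, and the eigenvalue equation gives $\Psi\in D(H_0)$. Thus all eigenvectors lie in $\D_1$, and in particular $\D$ is a core of $H$.

We can now integrate \eqref{eq:commutator} in time on finite linear combinations of eigenvectors. Take $f=\int_a^b\zeta_y\,dy$, so that $f'=\zeta_a-\zeta_b$. The result is \eqref{eq:conservation}. It extends to all states of finite energy, because by Proposition \ref{pr:energy} $a)$ and $c)$ both sides are form bounded by $H$.

\subsection{Dilations}\label{ap:dilation}

The fields $\phi^\lambda(x)=\phi(x/\lambda)$ and $\pi^\lambda(x)=\lambda^{-1}\pi(x/\lambda)$ are canonical on the circle of length $\lambda L$. In $\epsilon\Phi+i\Pi$ this substitution replaces $m$ by $\lambda m$, up to rescaling, and that changes $\epsilon$ by an operator of order $-1$. As in Propositions \ref{pr:normal} and \ref{pr:weld}, the dilation therefore preserves finiteness of $\omega(H_0)$ and is unitarily implemented.

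We have $\phi^\lambda_{\lambda\delta}(\lambda x)=\phi_\delta(x)$ and $j^\lambda_{\pm,\lambda\delta}(\lambda x)=\lambda^{-1}j_{\pm,\delta}(x)$. The subtractions in \eqref{eq:wick} satisfy, as $\delta\to0$,
\[
c_{\lambda\delta}-c_\delta\to-\frac{\log\lambda}{2\pi}\,,\qquad
d_\delta=\int|\hat\zeta(\delta k)|^2\Big(|k|+\frac{(\epsilon_k-|k|)^2}{2\epsilon_k}\Big)\frac{dk}{2\pi}=\frac{\text{const}}{\delta^2}+\frac{m^2}{4\pi}+o(1)\,.
\]
Inserting this into \eqref{eq:wick} gives \eqref{eq:dilation}. The form domain is preserved because only Wick polynomials of degree at most $2n$ occur.

\section{Stability of the welded interaction}\label{ap:stable}

We check that the variables \eqref{eq:Fpm} are stable. Let $\mu$ be the vacuum measure on the two auxiliary circles. Square brackets denote Wick powers with respect to $\mu$.

On $(-9,9)^2$ the covariance of $\mu$ differs from the vacuum covariance on the line by a smooth kernel. The operator $M\epsilon^{-1}M^*-\epsilon^{-1}$ has order at most $-2$, so its kernel is continuous. Therefore the variance of $(\tilde\phi_1)_\delta(x)$, minus $c_\delta$, converges uniformly on $[-3,3]$. It follows that
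\[
\wick{\tilde\phi_1^{2n}}(\zeta_y)=\sum_{l\le2n}\int f_l\,[\tilde\phi_1^{\,l}]\,dx\,,
\]
where the $f_l$ are supported in $[-3,3]$ and bounded uniformly in $|y|\le2$.

Define $F^\pm_\delta$ by replacing $\tilde\phi_1$ in this formula with $(M\phi_\delta)_1$, and by replacing $\wick{\phi_i^{2n}}(g)$ with its approximant in \eqref{eq:wick}. The covariance kernels of $(\phi,\phi_\delta)$ converge to that of $\phi$ in every $L^q(dx\,dx')$, $q<\infty$, at a rate $\delta^{\alpha(q)}$ with $\alpha(q)>0$. This remains true after applying $M\otimes M$, which is bounded on $L^q$. For jointly Gaussian centred variables, $\mathbb E\,[V^l][V'^{\,l}]=l!\,(\mathbb E\,VV')^l$. H\"older's inequality then gives $\|F^\pm-F^\pm_\delta\|_{L^2(\mu)}\le C\delta^\alpha$.

The variances of $\phi_\delta(x)$ and $(M\phi_\delta)(x)$ are $O(|\log\delta|)$. So for $l\le2n$,
\[
\big|[(M\phi_\delta)_1^l]\big|\le C\big(|M\phi_\delta|^{2n}+|\log\delta|^n\big)\,,\qquad
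\big(e^{-c_\delta\partial^2/2}z^{2n}\big)(\phi_{i,\delta})\ge\tfrac12\phi_{i,\delta}^{2n}-C|\log\delta|^n\,.
\]
By Proposition \ref{pr:M}, $\int_{-3}^3|M\phi_\delta|^{2n}\le C\sum_i\int_{-3}^3\phi_{i,\delta}^{2n}$. Since $g\ge0$ and $g=1$ on $[-3,3]$, we obtain $F^\pm_\delta\ge-C|\log\delta|^n$ once $A$ is large enough.

\end{document}
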